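\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cS}{\mathcal S}
\newcommand{\eps}{\varepsilon}
\newcommand{\ud}{\,\mathrm d}
\newcommand{\wds}{\stackrel{w}{\ll}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title[Differential subordination without orthogonality]{Sharp inequalities for subordinate martingales and harmonic functions without orthogonality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M,N$ be martingales in a Banach space $X$, with $N$ weakly differentially subordinate to $M$. We identify the best constant in
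$$\E\Psi(N_t)\le C\,\E\Phi(M_t),\qquad t\ge0,$$
for Borel $\Phi\ge0$ and continuous convex $\Psi\ge0$. It is the larger of the $\Phi,\Psi$-norms of $\pm\cS$, where $\cS$ is one explicit Fourier multiplier on the circle. The proof also covers orthogonal martingales, where it gives the theorem of Os\k{e}kowski and Yaroslavtsev on the Hilbert transform without the convexity of $\Phi$. As an application, we show that the martingale constant is optimal for subordinate harmonic functions on domains of $\R^d$, provided $\Phi$ is continuous and $d\ge\dim X+2$. This answers a question of Burkholder from 1989: his constant $p^*-1$ for real harmonic functions is sharp in every dimension $d\ge3$. In the plane it is not sharp unless $p=2$.
\end{abstract}

\maketitle

\section{Introduction}

Let $u$ be a harmonic function on the unit disc and let $v$ be its conjugate, with $v(0)=0$. By the theorem of M.~Riesz \cite{Ri}, $\|v\|_p\le C_p\|u\|_p$ for $1<p<\infty$. Pichorides \cite{Pi} and Cole found the optimal constant $\cot(\pi/(2p^*))$, where $p^*=\max\{p,p/(p-1)\}$. The gradients of $u$ and $v$ have equal length and are perpendicular, and Burkholder \cite{Bu89} discovered that a comparison of lengths is enough for an estimate. If $u,v$ are harmonic near the closure of a bounded domain $D\subset\R^d$ containing $0$, with $|v(0)|\le|u(0)|$ and $|\nabla v|\le|\nabla u|$ in $D$, then
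\begin{equation}\label{eq:burk}
\|v\|_{L^p(\omega)}\le(p^*-1)\|u\|_{L^p(\omega)},
\end{equation}
where $\omega$ is the harmonic measure with pole at $0$. He asked for the best constant in \eqref{eq:burk}. The problem is recorded as open in \cite[Subsection 4.5]{OY}, with the lower bound $\cot(\pi/(2p^*))$, and we know of no later solution.

For real martingales both constants are known to be sharp. Differential subordination alone gives $p^*-1$ (Burkholder \cite{Bu84}, Wang \cite{Wa}), and together with orthogonality it gives $\cot(\pi/(2p^*))$ (Ba\~nuelos and Wang \cite{BW}). Os\k{e}kowski and Yaroslavtsev \cite[Theorem 3.1]{OY} carried the second result over to separable Banach spaces. They showed that for continuous convex $\Phi,\Psi\ge0$ with $\Psi(0)=0$, the best constant in
\begin{equation}\label{eq:main}
\E\Psi(N_t)\le C\,\E\Phi(M_t),\qquad t\ge0,
\end{equation}
over \emph{orthogonal} weakly differentially subordinate martingales is the $\Phi,\Psi$-norm of the periodic Hilbert transform $\cH$.

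Without orthogonality the best constant has not been identified, even for $\Phi=\Psi=\|\cdot\|^p$. Denote it in this case by $c_{p,X}^p$. Let $\beta_{p,X}$ be the UMD constant of $X$ and $\hbar_{p,X}$ the norm of $\cH$ on $L^p(\T;X)$. Yaroslavtsev obtained the bound $\beta_{p,X}$ for purely discontinuous martingales \cite{Y1} and $\beta_{p,X}^2$ for continuous ones \cite{Y2}. In general, by \cite{Y2} and \cite{OY},
$$\max\{\beta_{p,X},\hbar_{p,X}\}\le c_{p,X}\le\beta_{p,X}+\hbar_{p,X}.$$
Lorist and van Neerven \cite{LvN} recently showed that each of $\beta_{p,X}$, $\hbar_{p,X}$ can be of the order of the square of the other. So neither of them describes $c_{p,X}$, even up to a constant factor.

Our aim is to remove orthogonality from the theorem of \cite{OY} while keeping an exact constant. The Hilbert transform shifts the phase of every frequency by a right angle. We replace it by an operator $\cS$ whose phase drifts slowly through all angles. Its symbol is
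\begin{equation}\label{eq:sigma}
\sigma(n)=\int_0^\infty\exp\Bigl(i\sqrt{\log(1+n/t)}\Bigr)te^{-t}\ud t,\qquad\sigma(-n)=\overline{\sigma(n)},\qquad n\ge0.
\end{equation}
We prove that the best constant in \eqref{eq:main}, over all weakly differentially subordinate martingales, is the larger of the $\Phi,\Psi$-norms of $\cS$ and $-\cS$. Here, and in the orthogonal case as well, $X$ may be any Banach space and $\Phi$ any nonnegative Borel function.

The paper is arranged as follows. Section 2 collects the facts on martingales and multipliers that we need. Section 3 is devoted to the main theorem. As in \cite{OY}, the proof passes through a special function and It\^o's formula. However, we do not split $N$ into a symmetric and an antisymmetric part, which is the source of the sum $\beta_{p,X}+\hbar_{p,X}$. We decompose the covariance of $(M,N)$ into planar rotations and treat all angles with a single function. Section 4 contains the applications. In Subsection 4.1 we obtain formulas for $c_{p,X}$ and the bound $c_{p,X}\le\beta_{p,X}^2$. In Subsection 4.2 we show that harmonic functions of $\dim X+2$ variables already require the full martingale constant. Subsection 4.3 returns to \eqref{eq:burk}, which for $p\ne2$ is sharp when $d\ge3$ and not sharp when $d=2$.

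\section{Preliminaries}

Banach spaces are real and $\R_+=[0,\infty)$. The unit circle $\T$ carries normalized Lebesgue measure. Filtrations satisfy the usual conditions, local martingales are c\`adl\`ag, and square brackets include the product of the initial values.

\subsection{Weak differential subordination and orthogonality}\label{ss:wds}
Let $M,N$ be $X$-valued local martingales. Following \cite{Y1}, we call $N$ \emph{weakly differentially subordinate} to $M$, and write $N\wds M$, if $[\langle M,x^*\rangle]-[\langle N,x^*\rangle]$ is nonnegative and nondecreasing for each $x^*\in X^*$. We call $M,N$ \emph{orthogonal} if $[\langle M,x^*\rangle,\langle N,x^*\rangle]=0$ for each $x^*$.

Suppose $X=\R^n$ and $N\wds M$. Write the matrix bracket of the continuous part of $(M,N)$ as $\int\Sigma\ud V$, where $V$ is its trace and $\Sigma=(\Sigma_{jk})_{j,k=1}^2\ge0$ has $n\times n$ blocks. Apply the definition to a countable dense set of functionals, separating initial values, jumps and continuous parts. We find that almost surely
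\begin{equation}\label{eq:structure}
N_0=\alpha_0M_0,\qquad\Delta N_t=\alpha_t\Delta M_t\quad(t>0),\qquad\Sigma_{22}\le\Sigma_{11}\quad\mathrm dV\text{-a.e.},
\end{equation}
for some $\alpha_t\in[-1,1]$. (If $|\langle y,x^*\rangle|\le|\langle x,x^*\rangle|$ for all $x^*$, then $y\in[-1,1]x$.) If $M,N$ are also orthogonal, then one can take all $\alpha_t=0$, and $\Sigma_{12}$ is skew-symmetric.

The next lemma is a finite-dimensional form of the classical unitary dilation of a contraction.

\begin{lemma}\label{lem:matrix}
Let $\Sigma\ge0$ be a real block matrix with $\Sigma_{22}\le\Sigma_{11}$, and let $\Sigma'$ be obtained by replacing $\Sigma_{22}$ with $\Sigma_{11}$. Then $\Sigma'$ is a finite sum $\sum_jw_jw_j^*$ with columns $w_j=(z_j,\lambda_jz_j)$, $z_j\in\C^n$, $\lambda_j\in\T$. If $\Sigma_{12}$ is skew-symmetric, one can take $\lambda_j\in\{i,-i\}$.
\end{lemma}

\begin{proof}
Since $\Sigma'\ge\Sigma\ge0$, we have $\Sigma'=\binom PR\binom PR^{T}$ for real $n\times2n$ matrices $P,R$. As $PP^T=RR^T$, there is an orthogonal matrix $O$ with $R=PO$. Take an orthonormal basis $(e_j)$ of $\C^{2n}$ with $Oe_j=\lambda_je_j$, and put $z_j=Pe_j$. Then $w_j=\binom PRe_j$, and the first claim follows.

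In the skew-symmetric case let $E_\pm=(\Sigma_{11}\pm i\Sigma_{12})/2$. These matrices are Hermitian and nonnegative, because $w^*\Sigma'w=4z^*E_\pm z$ for $w=(z,\pm iz)$. Write $E_\pm$ as a sum of matrices $z_jz_j^*$ and assign $\lambda_j=\pm i$ to its terms. The resulting sum $\sum w_jw_j^*$ has diagonal blocks $E_++E_-=\Sigma_{11}$ and upper right block $-i(E_+-E_-)=\Sigma_{12}$.
\end{proof}

\subsection{Fourier multipliers}
Let $m:\mathbb Z\to\C$ be bounded, with $m(-n)=\overline{m(n)}$. The multiplier $T_m$ commutes with taking real parts, and it acts boundedly on $L^2(\T;X_0)$ for each finite-dimensional $X_0\subset X$. In particular it acts on \emph{step functions}, that is, functions which are constant on each arc of a finite partition of $\T$. We use symbols of the form
\begin{equation}\label{eq:symbol}
m(0)=a_0,\qquad m(n)=\int_0^\infty a(n/t)\,te^{-t}\ud t\quad(n\ge1),
\end{equation}
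where $a_0\in[-1,1]$ and $a:(0,\infty)\to\C$ is Borel with $|a|\le1$. The choice $a\equiv-i$, $a_0=0$ gives $\cH$. The operators $\pm\cS=\pm T_\sigma$ are also of this form, with $a_0=\pm1$.

We say that $\lambda$ is a \emph{limit value} of $m$ if there are integers $n_j$ such that $m(n_j+l)\to\lambda$ for every $l\in\mathbb Z$. For $\cH$, both $i$ and $-i$ are limit values. By dominated convergence, $\sigma(n)-\exp(i\sqrt{\log n})\to0$ as $n\to\infty$. The sequence $\sqrt{\log n}$ is unbounded and its increments tend to zero, so every point of $\T$ is a limit value of $\sigma$ and of $-\sigma$.

The following representation uses the projection method of Gundy and Varopoulos \cite{GV}.

\begin{lemma}\label{lem:repr}
Let $m$ be given by \eqref{eq:symbol} and let $f:\T\to X$ be a step function. There are continuous martingales $N\wds M$ with values in the span of $f(\T)$, and a random variable $\zeta$ uniform on $\T$, such that
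$$M_1=f(\zeta),\qquad\E(N_1\mid\zeta)=T_mf(\zeta).$$
For $T_m=\cH$ the martingales can be taken orthogonal.
\end{lemma}

\begin{proof}
Let $F$ be the holomorphic function on the disc such that $\Re F$ is the Poisson integral of $f$ and $F(0)=\int_\T f$. Let $W$ be a complex Brownian motion started at $0$, with exit time $\tau$ from the disc. Put $A_t=a(-1/\log|W_t|^2)$ and
$$M_t=F(0)+\Re\int_0^{t\wedge\tau}F'(W)\ud W,\qquad N_t=a_0F(0)+\Re\int_0^{t\wedge\tau}AF'(W)\ud W.$$
After testing against $x^*$, the brackets $[M]$, $[N]$, $[M,N]$ have densities $|\langle F'(W),x^*\rangle|^2$ times $1$, $|A|^2$, $\Re A$, respectively. This gives the subordination, and the orthogonality when $a\equiv-i$, $a_0=0$.

Let $\zeta=W_\tau$, so that $M_\infty=f(\zeta)$, and let $J_n=\int_0^\tau AnW^{n-1}\ud W$. We have $\E J_n\zeta^k=0$ for $k\ge0$. For $k\ge1$, using the Green function $\pi^{-1}\log(1/r)$,
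\begin{align*}
\E J_n\bar\zeta^{\,k}&=2nk\,\E\int_0^\tau AW^{n-1}\overline W^{\,k-1}\ud t\\
&=4n^2\delta_{nk}\int_0^1a\Bigl(\frac{-1}{\log r^2}\Bigr)r^{2n-1}\log\frac1r\ud r=\delta_{nk}\,m(n),
\end{align*}
by the substitution $r^{2n}=e^{-t}$. Hence $\E(J_n\mid\zeta)=m(n)\zeta^n$. Summing the Taylor series of $F$ in $L^2$ gives $\E(N_\infty\mid\zeta)=T_mf(\zeta)$. Both martingales are bounded in $L^2$, so a deterministic change of time from $[0,\infty]$ to $[0,1]$ finishes the proof.
\end{proof}

\subsection{Martingales with rotated increments}
Let $\zeta_1,\zeta_2,\dots$ be independent and uniform on $\T$, and let $\Lambda\subset\C$. A \emph{$\Lambda$-pair} is a pair of random variables
\begin{equation}\label{eq:pair}
\xi=\sum_{k=1}^L\Re(z_k\zeta_k),\qquad\eta=\sum_{k=1}^L\Re(\lambda_kz_k\zeta_k).
\end{equation}
Here the $\lambda_k\in\Lambda$ are constants, and $z_k=z_k(\zeta_1,\dots,\zeta_{k-1})$ are bounded Borel functions with values in a finite-dimensional subspace of $X+iX$. Thus $\xi,\eta$ are real parts of analytic martingales (see \cite{Ed}).

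\section{Main theorem}

For $\Phi,\Psi:X\to\R_+$, the \emph{$\Phi,\Psi$-norm} $|T_m|_{\Phi,\Psi}\in[0,\infty]$ is defined as in \cite{OY}. It is the infimum of all $C>0$ such that $\int_\T\Psi(T_mf)\le C\int_\T\Phi(f)$ for every step function $f:\T\to X$.

\begin{theorem}\label{thm:main}
Let $X$ be a Banach space, let $\Phi:X\to\R_+$ be Borel, let $\Psi:X\to\R_+$ be continuous and convex, and let $0<C<\infty$.
\begin{enumerate}
\item[(i)] The inequality \eqref{eq:main} holds for all $X$-valued martingales $M$ and local martingales $N\wds M$ if and only if
$$C\ge\max\bigl\{|\cS|_{\Phi,\Psi},\,|{-\cS}|_{\Phi,\Psi}\bigr\}.$$
\item[(ii)] It holds for all such $M,N$ which are also orthogonal if and only if $C\ge|\cH|_{\Phi,\Psi}$.
\end{enumerate}
In both cases the best constant is unchanged if only continuous martingales are admitted.
\end{theorem}

If $\Phi$ or $\Psi$ is even, the constant in (i) is simply $|\cS|_{\Phi,\Psi}$.

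We prove the two parts together. Put $\Lambda=\T$, $I=[-1,1]$ in case (i), and $\Lambda=\{i,-i\}$, $I=\{0\}$ in case (ii). The link between operators and martingales is the condition
\begin{equation}\label{eq:P}
\E\Psi(\alpha x+\eta)\le C\,\E\Phi(x+\xi)\quad\text{for all $x\in X$, $\alpha\in I$ and $\Lambda$-pairs }(\xi,\eta).
\end{equation}
By the convexity of $\Psi$, only the endpoints of $I$ need to be checked. We first derive \eqref{eq:P} from the operator bound. From \eqref{eq:P} we build a special function, and It\^o's formula then gives \eqref{eq:main} in finite dimensions. General $X$ and $\Phi$ are treated last.

The first step is Bourgain's transference argument \cite{Bo}; see also \cite{GMS}.

\begin{lemma}\label{lem:transfer}
Let $\dim X<\infty$ and let $\Phi$ be continuous. If $|T_m|_{\Phi,\Psi}\le C$ and each point of $\Lambda$ is a limit value of $m$, then the inequality in \eqref{eq:P} holds for $\alpha=m(0)$.
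\end{lemma}

\begin{proof}
The operator inequality extends to trigonometric polynomials by uniform approximation, the $L^2$-boundedness of $T_m$ and Fatou's lemma. Taking Fej\'er means, we may assume that all $z_k$ in \eqref{eq:pair} are trigonometric polynomials. For $\zeta\in\T^L$ and integers $n_1,\dots,n_L$, let $\zeta(\theta)=(\zeta_ke^{in_k\theta})_{k\le L}$ and $f_\zeta(\theta)=x+\xi(\zeta(\theta))$.

The $k$th summand of $f_\zeta$ has the form $\Re\sum_lc_l(\zeta)e^{i(n_k+l)\theta}$. The finite range of $l$ and the bounded functions $c_l$ are determined by $n_1,\dots,n_{k-1}$. Given $\eps>0$, we can therefore choose $n_1,\dots,n_L$ in turn so that
$$\|T_mf_\zeta(\theta)-m(0)x-\eta(\zeta(\theta))\|\le\eps\qquad\text{for all }\zeta,\theta.$$
Apply the operator inequality to $f_\zeta$, integrate over $\zeta$ and let $\eps\to0$.
\end{proof}

Let $\check\Phi$ be the largest convex minorant of $\Phi$. The construction below follows Burkholder \cite{Bu86}. For $\Lambda=\{i,-i\}$ it corresponds to the plurisubharmonic function of \cite{HKV,OY}, and the argument for concavity in $x$ comes from \cite[Proposition 2.11]{OY}.

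\begin{proposition}\label{prop:U}
Let $\dim X<\infty$, let $\Phi$ be continuous and assume \eqref{eq:P}. There is a continuous $U:X\times X\to\R$, concave in the first variable and convex in the second, such that for all $x,y\in X$, $\alpha\in I$, $z\in X+iX$ and $\lambda\in\Lambda$,
\begin{gather}
U(x,\alpha x)\le0,\qquad U(x,y)\ge\Psi(y)-C\check\Phi(x),\label{eq:size}\\
\int_\T U\bigl(x+\Re(z\zeta),y+\Re(\lambda z\zeta)\bigr)\ud\zeta\le U(x,y).\label{eq:mean}
\end{gather}
\end{proposition}

\begin{proof}
Define
$$U(x,y)=\sup\bigl\{\E\Psi(y+\eta)-C\,\E\Phi(x+\xi):(\xi,\eta)\text{ is a $\Lambda$-pair}\bigr\}.$$
This function has values in $(-\infty,\infty]$, is lower semicontinuous and is convex in $y$. It majorizes $\Psi(y)-C\Phi(x)$, and $U(x,\alpha x)\le0$ by \eqref{eq:P}.

The integrand in \eqref{eq:mean} is a supremum of continuous functions of $\zeta$, one for each $\Lambda$-pair. By Lindel\"of's theorem, countably many of them, $\varphi_1,\varphi_2,\dots$, have the same supremum. Fix $J$ and partition $\T$ into Borel sets $A_1,\dots,A_J$ with $\varphi_j=\max_{l\le J}\varphi_l$ on $A_j$. Form a $\Lambda$-pair whose first step is given by $(z,\lambda)$. For $j=1,\dots,J$ in turn, append the steps of the $j$th pair, written in fresh variables and multiplied by $\mathbf 1_{A_j}(\zeta_1)$. This pair shows that $U(x,y)\ge\int_\T\max_{j\le J}\varphi_j$, and \eqref{eq:mean} follows as $J\to\infty$.

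Since $-i\in\Lambda$, for any $x,y,h\in X$ the function $\varphi(s+it)=U(x+sh,y+th)$ is superharmonic or identically $+\infty$. It is also convex in $t$. Take first $y=0$. Then $\varphi(0)\le0$, so $\{\varphi=\infty\}$ is polar. If $\varphi(i)$ were infinite, convexity would put the half-line $i[1,\infty)$ into this set, which is impossible. Thus $U$ is finite everywhere.

For general $y$, the radial mollifications of $\varphi$ are superharmonic and convex in $t$, hence concave in $s$. They converge pointwise to $\varphi$, so $U$ is concave in $x$. A finite concave-convex function is continuous \cite[Theorem 35.1]{Ro}. Finally, $x\mapsto(\Psi(y)-U(x,y))/C$ is a convex minorant of $\Phi$, which gives the second inequality in \eqref{eq:size}.
\end{proof}

\begin{proposition}\label{prop:ito}
Let $\dim X<\infty$, let $\Phi$ be continuous and assume \eqref{eq:P}. Then \eqref{eq:main} holds for all $M,N$ as in the corresponding part of Theorem \ref{thm:main}.
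\end{proposition}

\begin{proof}
We identify $X$ with $\R^n$ and assume $\E\Phi(M_t)<\infty$.

\emph{Step 1. Mollification.} Let $\rho$ be a smooth, compactly supported probability density on $X\times X$. For $0<\eps<1$ set
$$U_\eps(\mathbf x)=\int U((1-\eps)\mathbf x+\eps\mathbf y)\rho(\mathbf y)\ud\mathbf y.$$
These smooth functions tend to $U$ locally uniformly. They are concave-convex and satisfy \eqref{eq:mean}. By \eqref{eq:size} and the convexity of $\check\Phi\ge0$, the functions $G_\eps(x,y)=U_\eps(x,y)+C\check\Phi(x)$ are bounded below, uniformly in $\eps$. Letting $z\to0$ along a ray in \eqref{eq:mean}, we get
\begin{equation}\label{eq:hess}
w^*(D^2U_\eps)w\le0\qquad\text{for }w=(z,\lambda z),\ z\in\C^n,\ \lambda\in\Lambda.
\end{equation}

\emph{Step 2. It\^o's formula.} We apply It\^o's formula to $U_\eps(Z)$, where $Z=(M,N)$. The function $U_\eps$ is concave in every direction $(h,\alpha h)$ with $\alpha\in I$. In case (ii) this is the concavity in $x$. In case (i) the second derivative in that direction is convex in $\alpha$, and it is nonpositive at $\alpha=\pm1$ by \eqref{eq:hess}. So, by Subsection \ref{ss:wds}, all jump terms are nonpositive.

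For the second order term, the convexity in $y$, Lemma \ref{lem:matrix} and \eqref{eq:hess} give
$$\operatorname{tr}(\Sigma\,D^2U_\eps)\le\operatorname{tr}(\Sigma'D^2U_\eps)=\sum_jw_j^*(D^2U_\eps)w_j\le0.$$
Hence $U_\eps(Z_s)\le U_\eps(Z_0)+J_s$ for all $s$, where $J$ is a local martingale with $J_0=0$.

\emph{Step 3. Passage to the limit.} Let $(\tau_k)$ localize $J$ and let $A=\{|Z_0|\le R\}$. Since $M$ is a martingale, $\E\check\Phi(M_{t\wedge\tau_k})\le\E\check\Phi(M_t)\le\E\Phi(M_t)$. Therefore
$$\E\mathbf 1_AG_\eps(Z_{t\wedge\tau_k})\le\E\mathbf 1_AU_\eps(Z_0)+C\,\E\Phi(M_t).$$
Let $k\to\infty$ and then $\eps\to0$, using Fatou's lemma on the left. By \eqref{eq:size} we obtain $\E\mathbf 1_A\Psi(N_t)\le C\,\E\Phi(M_t)$. It remains to let $R\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}: sufficiency]
Let $T$ stand for either of $\pm\cS$ in case (i), and for $\cH$ in case (ii), so that $|T|_{\Phi,\Psi}\le C$. If $\dim X<\infty$ and $\Phi$ is continuous, we are done by Lemma \ref{lem:transfer} and Proposition \ref{prop:ito}.

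In general, $N_t$ lies almost surely in a separable subspace. Choose continuous affine functions $\ell_0=0,\ell_1,\ell_2,\dots$ on $X$, all below $\Psi$, whose supremum equals $\Psi$ on that subspace. Fix $n$, and let $q:X\to\tilde X$ be the quotient map by the common kernel of the linear parts of $\ell_1,\dots,\ell_n$. Then $\dim\tilde X<\infty$ and $\max_{k\le n}\ell_k=\tilde\Psi\circ q$, with $\tilde\Psi\ge0$ convex and Lipschitz. Put
$$\tilde\Phi(\tilde x)=\inf\Bigl\{\sum_j\theta_j\Phi(x_j):\ \sum_j\theta_jqx_j=\tilde x\Bigr\},$$
the infimum being taken over finite convex combinations. This function is finite and convex, hence continuous, and $\tilde\Phi\circ q\le\Phi$.

We claim that $|T|_{\tilde\Phi,\tilde\Psi}\le C$. Take a step function $\tilde f:\T\to\tilde X$, and for each of its values choose a combination which is optimal up to $\eps$. Divide each arc of constancy into $k$ equal arcs, divide these in the proportions $\theta_j$, and assign the values $x_j$ to the pieces. We get step functions $f_k:\T\to X$ with $qf_k\to\tilde f$ weakly in $L^2$. Then $qTf_k\to T\tilde f$ weakly. Since $g\mapsto\int_\T\tilde\Psi(g)$ is weakly lower semicontinuous,
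$$\int_\T\tilde\Psi(T\tilde f)\le\liminf_k\int_\T\Psi(Tf_k)\le C\liminf_k\int_\T\Phi(f_k)\le C\int_\T\tilde\Phi(\tilde f)+C\eps.$$
This proves the claim.

The pair $(qM,qN)$ inherits the assumptions on $(M,N)$. By the finite-dimensional case,
$$\E\max_{k\le n}\ell_k(N_t)\le C\,\E\tilde\Phi(qM_t)\le C\,\E\Phi(M_t),$$
and monotone convergence gives \eqref{eq:main}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}: necessity]
For $T$ as above and a step function $f$, take the continuous martingales of Lemma \ref{lem:repr}. Jensen's inequality and \eqref{eq:main} give
\[\int_\T\Psi(Tf)\le\E\Psi(N_1)\le C\,\E\Phi(M_1)=C\int_\T\Phi(f).\qedhere\]
\end{proof}

\begin{remark}\label{rem:P}
The last proof uses only martingales with finite-dimensional range. In view of Proposition \ref{prop:ito}, for any $X$ and continuous $\Phi$, the condition \eqref{eq:P} in case (i) therefore implies $|{\pm\cS}|_{\Phi,\Psi}\le C$.
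\end{remark}

\begin{remark}
If $M$ is only a local martingale, localized by $(\tau_k)$, then Fatou's lemma gives \eqref{eq:main} with $\liminf_k\E\Phi(M_{t\wedge\tau_k})$ in place of $\E\Phi(M_t)$. The local martingale formulation in \cite{OY} should be read in this way too. Indeed, let $(M,N)$ be a planar Brownian motion started at $(1,0)$ and stopped on the vertical axis, with $[0,\infty]$ compressed to $[0,1]$. Then $M_1=0$, while $N_1$ has the Cauchy distribution.
\end{remark}

\section{Applications}

\subsection{The best constant in the $L^p$-inequality}
For real $s\ne0$, let $\cH_s$ be the multiplier with symbol $|n|^{is\operatorname{sgn}n}$ for $n\ne0$, and $1$ for $n=0$. The limit formula below is an analogue of the relation between UMD constants and imaginary powers of the Laplacian found in \cite{GD,GMS}.

\begin{corollary}\label{cor:Lp}
For any Banach space $X$ and $1<p<\infty$, with operator norms taken on $L^p(\T;X)$,
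$$c_{p,X}=\|\cS\|=\lim_{s\to0}\|\cH_s\|\le\beta_{p,X}^2.$$
\end{corollary}

In terms of $\beta_{p,X}$ alone, the bound obtained in \cite[Subsection 4.4]{OY} is $\beta_{p,X}^2+\beta_{p,X}$. By \cite{LvN}, the exponent $2$ cannot be lowered.

\begin{proof}
The first equality is Theorem \ref{thm:main}. In \eqref{eq:P} it now suffices to consider $\alpha=1$, since $(\xi,-\eta)$ is a $\T$-pair whenever $(\xi,\eta)$ is. Every point of $\T$ is a limit value of the symbol of $\cH_s$, so $\|\cS\|\le\|\cH_s\|$ by Lemma \ref{lem:transfer} and Remark \ref{rem:P}. Conversely, let $\gamma_s=|\Gamma(2-is)|\le1$. Then $\gamma_s\cH_s$ has the form \eqref{eq:symbol}, with $a(r)=\gamma_sr^{is}/\Gamma(2-is)$ and $a_0=\gamma_s$. Lemma \ref{lem:repr} gives $\gamma_s\|\cH_s\|\le c_{p,X}$, and $\gamma_s\to1$.

For the upper bound we use the standard decoupling argument (cf.\ \cite[Section 4.4]{HNVW}). Let $(\zeta_k')$ be an independent copy of $(\zeta_k)$. Define $\xi',\eta'$ by \eqref{eq:pair} with $z_k\zeta_k'$ in place of $z_k\zeta_k$; they have the same law. If $d_k,d_k'$ are the summands of $\xi,\xi'$, then
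$$x,\quad\tfrac12(d_1+d_1'),\quad\tfrac12(d_1-d_1'),\quad\tfrac12(d_2+d_2'),\quad\tfrac12(d_2-d_2'),\ \dots$$
is a martingale difference sequence. Hence $x+\xi$ and $x+\xi'$ are $\pm1$-transforms of each other, and the same holds for $x+\eta$ and $x+\eta'$. Thus $\|x+\eta\|_p\le\beta_{p,X}\|x+\xi'\|_p\le\beta_{p,X}^2\|x+\xi\|_p$, and Remark \ref{rem:P} applies.
\end{proof}

\subsection{Weakly differentially subordinate harmonic functions}
Let $D\subset\R^d$ be a bounded domain containing $0$. From now on $W$ is a Brownian motion in $\R^d$ started at $0$, $\tau$ is its exit time from $D$, and $\omega$ is the law of $W_\tau$. Let $u,v$ be harmonic near $\overline D$, with values in a finite-dimensional subspace of $X$. We call $(D,u,v)$ \emph{admissible} if $v(0)\in[-1,1]u(0)$ and
\begin{equation}\label{eq:harmsub}
|\nabla\langle v,x^*\rangle|\le|\nabla\langle u,x^*\rangle|\quad\text{on }\overline D,\qquad x^*\in X^*.
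\end{equation}
For $X=\R^n$, we call an admissible triple \emph{strict} if \eqref{eq:harmsub} is strict on $\overline D$ for all $x^*\ne0$.

\begin{theorem}\label{thm:harm}
Let $\Phi,\Psi:X\to\R_+$ be continuous, with $\Psi$ convex, and let $0<C<\infty$. If $d\ge\dim X+2$, then
\begin{equation}\label{eq:harm}
\int_{\partial D}\Psi(v)\ud\omega\le C\int_{\partial D}\Phi(u)\ud\omega
\end{equation}
holds for all admissible triples in $\R^d$ if and only if $C\ge\max\{|\cS|_{\Phi,\Psi},|{-\cS}|_{\Phi,\Psi}\}$. For infinite-dimensional $X$ the same is true when all dimensions $d$ are allowed.
\end{theorem}

For $L^p$-norms, \cite[Subsection 4.5]{OY} placed the best constant between $\hbar_{p,X}$ and $\beta_{p,X}+\hbar_{p,X}$. The theorem identifies it as $c_{p,X}$.

We will reproduce the steps of \eqref{eq:pair} one at a time. Each step is carried by rapidly oscillating harmonic functions living on small discs, which we cut out of $D$ near the boundary. The discs are tilted so that the new gradients do not spoil \eqref{eq:harmsub}. Successive corrections of a harmonic function at finer and finer boundary scales were used for other purposes by Wolff \cite{Wo}. We begin with the building block.

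\begin{lemma}\label{lem:wave}
Write $s=(s',s_d)\in\R^{d-1}\times\R$, where $d\ge3$, and let $\nu=ie_1-e_d$. Let $\chi\in C_c^\infty(\R^{d-1})$ be radial with $0\le\chi\le1$. For $\mu\ge1$ put $E(s)=\chi(s')e^{\pm\mu\nu\cdot s}$, where $\pm$ is the sign of $s_d$. There is a complex harmonic function $w$ on the complement of $\operatorname{supp}\chi\times\{0\}$ such that, on that set,
$$|w-E|\le K\mu^{-1},\qquad|\nabla w\mp\mu E\nu|\le K\mu^{-1/2}(1+\mu|E|).$$
The constant $K$ depends only on $\chi$ and $d$.
\end{lemma}

\begin{proof}
By continuity it suffices to prove the estimates for $s_d\ne0$. The function
$$w^+(s)=\frac1{|S^{d-1}|}\int_{\R^{d-1}}\frac{s_d+i(s_1-r_1)}{|s-(r,0)|^d}\,\chi(r)e^{i\mu r_1}\ud r$$
is harmonic on the required set. Write $\chi(s')=\int\hat\chi(y)e^{iy\cdot s'}\ud y$ and $k=y+\mu e_1$. The Fourier transforms of the Poisson and conjugate Poisson kernels give
$$w^+(s)=\int\hat\chi(y)\,\frac12\Bigl(\operatorname{sgn}s_d+\frac{k_1}{|k|}\Bigr)e^{ik\cdot s'-|k||s_d|}\ud y.$$
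As $\hat\chi$ decays rapidly, the region $|y|>\mu/2$ contributes $O(1/\mu)$ to all integrals below. For $|y|\le\mu/2$ we have $k_1/|k|=1+O(|y|^2/\mu^2)$. So $w^+$ and $\nabla w^+$ are $O(1/\mu)$ when $s_d<0$. Uniformly in $s_d>0$, Taylor's formula gives
\begin{align*}
e^{-|k|s_d}&=e^{-\mu s_d}(1-y_1s_d)+O(|y|^2/\mu^2),\\
(ik,-|k|)&=\mu\nu+(iy,-y_1)+O(|y|^2/\mu).
\end{align*}
The terms linear in $y$ integrate to first derivatives of $\chi$. Hence, for $s_d>0$, we have $w^+=E+O(1/\mu)$ and
$$\nabla w^+=\mu E\nu+O\bigl((1+\mu s_d)e^{-\mu s_d}|\nabla\chi(s')|\bigr)+O(1/\mu).$$
Since $\chi\ge0$ has bounded second derivatives, $|\nabla\chi|=O(\sqrt\chi)$. So the middle term is $O(|E|^{1/2})$, and $|E|^{1/2}\le\mu^{-1/2}(1+\mu|E|)$. The function $w(s)=w^+(s)+w^+(-s)$ has the stated properties.
\end{proof}

\begin{lemma}\label{lem:step}
Let $X=\R^n$ and $d\ge n+2$. Let $(D,u,v)$ be strict, let $z:\overline D\to\C^n$ be continuous and let $|\lambda|<1$. Then there are strict triples $(D_j,u_j,v_j)$ with $\overline{D_j}\subset D$, and continuous functions $w_j:\overline{D_j}\to\C$, with the following properties.
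\begin{enumerate}
\item[(a)] The functions $u_j-u$ and $v_j-v$ vanish at $0$ and are bounded on $\overline{D_j}$ by $\sup|z|+1$.
\item[(b)] If $Y_j$ is the exit point of $W$ from $D_j$, $Y=W_\tau$, and $\zeta$ is uniform on $\T$ and independent of $W$, then in law
$$\bigl(Y_j,w_j(Y_j),(u_j-u)(Y_j),(v_j-v)(Y_j)\bigr)\to\bigl(Y,\zeta,\Re(z(Y)\zeta),\Re(\lambda z(Y)\zeta)\bigr).$$
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Step 1. Choice of directions.} For $s\in\overline D$, the $n\times d$ matrix $\nabla u(s)-\lambda\nabla v(s)$ has a kernel of complex dimension at least $2$. The bilinear expression $\nu\cdot\nu$ thus has a nontrivial zero in this kernel. After scaling, this zero is $\nu(s)=ie(s)-e'(s)$ with $e(s),e'(s)\in\R^d$ orthonormal.

Let $|x^*|=1$, $P=\nabla\langle u,x^*\rangle(s)$ and $P'=\nabla\langle v,x^*\rangle(s)$. We have $P\cdot\nu=\lambda P'\cdot\nu$, and $|\Re(t\nu)|=|t|$ for $t\in\C$. So the mixed terms cancel in
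$$|P+\Re(t\nu)|^2-|P'+\Re(\lambda t\nu)|^2=|P|^2-|P'|^2+(1-|\lambda|^2)|t|^2.$$
By strictness and compactness, there is $\kappa>0$, independent of $s,x^*,t$, such that
\begin{equation}\label{eq:gap}
|P+\Re(t\nu)|-|P'+\Re(\lambda t\nu)|\ge\kappa(1+|t|).
\end{equation}

\emph{Step 2. The discs.} Take $0<\delta<\operatorname{dist}(0,\partial D)$ so small that $\nabla u,\nabla v$ oscillate by at most $\kappa/8$ on subsets of $\overline D$ of diameter at most $\delta$. Decompose $D$ into Whitney cubes, so that $\operatorname{diam}Q\le\operatorname{dist}(Q,\partial D)\le4\operatorname{diam}Q$. Keep the cubes contained in the $\delta$-neighbourhood of $\partial D$; they cover all points of $D$ close enough to $\partial D$. In each such $Q$, with centre $s_Q$, place the closed $(d-1)$-dimensional disc with centre $s_Q$, normal $e'(s_Q)$ and radius a quarter of the side of $Q$.

By scaling, a Brownian motion started anywhere in $Q$ hits this disc before leaving the ball $B(s_Q,\operatorname{diam}Q)\subset D$ with probability at least $c_d>0$. Apply L\'evy's zero-one law at the first times when $\operatorname{dist}(W,\partial D)\le1/k$, $k\to\infty$. It follows that $W$ almost surely hits some disc before $\tau$.

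We now retain only finitely many cubes, chosen so that one of their discs is hit before $\tau$ with probability greater than $1-\delta$. Remove these discs from $D$, let $D'$ be the component containing $0$, and let $\tau'$ be the exit time from $D'$. The rims of the discs have codimension two and are polar. So we can choose smooth radial functions $0\le\chi_Q\le1$, compactly supported inside the discs, such that the event
$$A=\{\text{$W_{\tau'}$ lies in the disc of some $Q$, and }\chi_Q(W_{\tau'})=1\}$$
has probability greater than $1-\delta$.

\emph{Step 3. The new functions.} Let $w_Q,E_Q$ be given by Lemma \ref{lem:wave} for $\chi_Q$, in coordinates centred at $s_Q$ with $e_1=e(s_Q)$ and $e_d=e'(s_Q)$. On $D'$ put
$$w=\sum_Qw_Q,\qquad F=\sum_Qz(s_Q)\bigl(w_Q-w_Q(0)\bigr),$$
and $\tilde u=u+\Re F$, $\tilde v=v+\Re(\lambda F)$. Below, $o(1)$ refers to $\mu\to\infty$ with the discs and the $\chi_Q$ fixed, and it is uniform on $D'$.

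Outside the interior of $Q$ we have $\mu E_Q=o(1)$, so $w_Q$ and $\nabla w_Q$ are $o(1)$ there. The cubes have disjoint interiors and miss $0$. Hence $|F|\le\sup|z|+o(1)$, which will give (a).

Let $|x^*|=1$ and let $s\in D'$ be interior to a retained cube $Q$. Put $t=\pm\mu E_Q(s)\langle z(s_Q),x^*\rangle$, with the sign as in Lemma \ref{lem:wave}, and evaluate $P,P',\nu$ at $s_Q$. By that lemma, the gradients of $\langle\tilde u,x^*\rangle$ and $\langle\tilde v,x^*\rangle$ at $s$ differ from $P+\Re(t\nu)$ and $P'+\Re(\lambda t\nu)$, respectively, by at most $\kappa/8+o(1)(1+|t|)$. At the remaining points of $D'$ the same holds with $t=0$ and $P,P'$ evaluated at $s$. By \eqref{eq:gap}, for large $\mu$ the triple $(D'',\tilde u,\tilde v)$ is strict for every domain $D''\ni0$ with $\overline{D''}\subset D'$.

\emph{Step 4. Boundary values.} On $A$, let $Q$ be the cube whose disc is hit. Since $W_{\tau'}$ is not on the rim, $W$ stays strictly on one side of the hyperplane of that disc during some interval $(r,\tau')$. With the sign of that side, put $\Theta=\pm e(s_Q)\cdot(W_{\tau'}-s_Q)$. This variable does not depend on $\mu$, and $E_Q(W_t)\to e^{i\mu\Theta}$ as $t\uparrow\tau'$.

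For some rational $r>0$, $W_{\tau'}$ is the first point of the hyperplane visited after time $r$. For fixed $r$ and $Q$, that first point has a density on the hyperplane. Therefore the law of $\Theta$ on $A$ is absolutely continuous. By the Riemann--Lebesgue lemma, $\E\mathbf 1_A\varphi(W_{\tau'})e^{ik\mu\Theta}\to0$ for all bounded Borel $\varphi$ and integers $k\ne0$. Thus, conditionally on $A$, the pair $(W_{\tau'},e^{i\mu\Theta})$ tends in law to $(W_{\tau'},\zeta)$ as $\mu\to\infty$.

Let $D''$ run through an exhaustion of $D'$. The exit times from $D''$ increase to $\tau'$. On $A$, the values of $w$ and $F$ at the exit points are eventually within $o(1)$ of $e^{i\mu\Theta}$ and $z(s_Q)e^{i\mu\Theta}$, and $|s_Q-W_{\tau'}|\le\delta$. Finally, as $\delta\to0$ we have $\mathbb P(A)\to1$, and $\tau'\to\tau$ almost surely, because $\tau'\le\tau$ and $\operatorname{dist}(W_{\tau'},\partial D)\le\delta$. Choosing first $\delta$ small, then $\mu$ large, and then $D''$ large, we obtain a sequence of triples $(D'',\tilde u,\tilde v)$ and functions $w$ satisfying (b).
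\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:harm}]
For an admissible triple, $M_t=u(W_{t\wedge\tau})$ and $N_t=v(W_{t\wedge\tau})$ are bounded martingales with $N\wds M$. So the condition on $C$ is sufficient in every dimension, by Theorem \ref{thm:main}.

For the converse, by Remark \ref{rem:P} it is enough to deduce \eqref{eq:P} in case (i) from \eqref{eq:harm}. Each instance of \eqref{eq:P} involves only a finite-dimensional subspace, so let $X=\R^n$ and $d\ge n+2$. Fix $x$, $\alpha$ and a pair \eqref{eq:pair}. By approximation we may assume that $|\lambda_k|<1$ and that each $z_k$ is a bounded continuous function on $\C^{k-1}$. Let $\xi_k,\eta_k$ be the partial sums in \eqref{eq:pair}, and put $R_k=|x|+1+\sum_{j\le k}(\sup|z_j|+1)$.

Let $\mathcal L_k$ be the set of laws of $(u,v,\ell)(W_\tau)$, where $(D,u,v)$ is strict, $(u,v)(0)=(x,\alpha x)$, $|u|,|v|\le R_k$ on $\overline D$, and $\ell:\overline D\to\C^k$ is continuous. We claim that the law of
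$$(x+\xi_k,\ \alpha x+\eta_k,\ (\zeta_1,\dots,\zeta_k))$$
lies in the weak closure of $\mathcal L_k$.

For $k=0$, take small balls, $v\equiv\alpha x$, and an affine map $u$ onto $\R^n$ with $u(0)=x$. For the inductive step, consider the map which sends the law of $(a,b,l)$ to the law of
$$\bigl(a+\Re(z_k(l)\zeta),\ b+\Re(\lambda_kz_k(l)\zeta),\ (l,\zeta)\bigr),$$
with $\zeta$ independent and uniform on $\T$. This map is weakly continuous. By Lemma \ref{lem:step} with $z=z_k\circ\ell$, and with $(\ell,w_j)$ as the new $\ell$, it takes $\mathcal L_{k-1}$ into the closure of $\mathcal L_k$. The claim follows.

Since $u$ and $v$ stay bounded by $R_L$, the inequality \eqref{eq:harm} passes to the closure of $\mathcal L_L$. This gives \eqref{eq:P}.
\end{proof}

\subsection{Burkholder's problem}
Let $C_p(d)$ be the best constant in \eqref{eq:burk} over all real-valued admissible triples in $\R^d$.

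\begin{theorem}\label{thm:burk}
Let $1<p<\infty$. Then $C_p(d)=p^*-1$ for every $d\ge3$. If $p\ne2$, then $C_p(2)<p^*-1$.
\end{theorem}

In particular, the condition $d\ge\dim X+2$ in Theorem \ref{thm:harm} cannot be relaxed for $X=\R$.

\begin{proof}
The first assertion follows from Theorem \ref{thm:harm} and Corollary \ref{cor:Lp}, since $c_{p,\R}=p^*-1$ by \cite{Bu84,Wa}.

For the second, suppose there is a sequence of planar admissible triples with $\|u\|_p=1$ and $\|v\|_p\to p^*-1>1$, the norms being those of $L^p(\omega)$. We suppress the index. Limits refer to this sequence, and $c,K$ denote positive constants depending only on $p$.

\emph{Step 1. Reductions.} Eventually $v$, and hence $u$, is nonconstant. By Sard's theorem, after adding small constants to $u,v$ we may assume that $|v(0)|<|u(0)|$ and that $u,v$ have finitely many common zeros in $\overline D$. Points are polar, so after shrinking $D$ slightly we may assume that, near $\overline D$, we have $r=(u^2+v^2)^{1/2}>0$ and $|\nabla v|\le|\nabla u|$. These changes affect the norms arbitrarily little, and we renormalize.

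The function
$$h=a+ib=\frac{\partial_1v-i\partial_2v}{\partial_1u-i\partial_2u}$$
extends holomorphically, with $|h|\le1$, and $|y\nabla v-x\nabla u|=|yh-x||\nabla u|$ for real $x,y$. Put $G[\varphi]=\frac12\E\int_0^\tau\varphi(W_t)\ud t$, so that $\E\varphi(W_\tau)=\varphi(0)+G[\Delta\varphi]$ for smooth $\varphi$. Let $g=r^{p-2}|\nabla u|^2$. Since $\Delta r^p\ge cg$, we have $G[g]\le K$.

\emph{Step 2. Near equality in Burkholder's proof.} For $x,y\ge0$ let $B(x,y)=(y-(p^*-1)x)(x+y)^{p-1}$. Burkholder's majorization \cite{Bu89} states that
$$y^p-(p^*-1)^px^p\le p(1-1/p^*)^{p-1}B(x,y).$$
Hence $\liminf\int B(|u|,|v|)\ud\omega\ge0$. A direct computation shows that $B_x(0,y)\le0$, $B_y(x,0)\le0$, and that the second differential of $B$ is
$$-c\bigl[(x+y)^{p-2}(\mathrm dx^2-\mathrm dy^2)+|p-2|\,\theta\,(x+y)^{p-3}(\mathrm dx+\mathrm dy)^2\bigr],$$
where $\theta=x$ if $p>2$ and $\theta=y$ if $p<2$. Accordingly, let $(f_1,f_2)=(u,v)$ if $p>2$ and $(f_1,f_2)=(v,u)$ if $p<2$. Put $\rho=1-|h|^2$.

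In the It\^o--Tanaka formula for $B(|u(W)|,|v(W)|)$ the local time terms are nonpositive. Also $|\nabla u\pm\nabla v|\ge|b||\nabla u|$. Therefore
$$\int B(|u|,|v|)\ud\omega\le-(p^*-2)|u(0)|^p-cG[\rho g]-cG[b^2g|f_1|/r],$$
and we conclude that
\begin{equation}\label{eq:small}
r(0)\to0,\qquad G[\rho g]\to0,\qquad G[b^2g|f_1|/r]\to0.
\end{equation}

\emph{Step 3. The function $h$ is almost real.} For $0<\delta<1$ let $R=(f_1^2+\delta^2f_2^2)^{1/2}$. Then $R\le r$, $|\nabla R|\le2|\nabla u|$ and $\Delta R=\delta^2R^{-3}|uh-v|^2|\nabla u|^2$. Taking imaginary parts of $uh-v$ and $\bar h(uh-v)$, we see that $|uh-v|\ge|b|\max\{|u|,|v|\}$. Consequently
$$\Delta(r^{p-1}R)\ge c\delta^{-1}b^2g\,\mathbf 1_{\{|f_1|\le\delta r\}}-Kg,$$
and so $G[b^2g]\le K\delta+\delta^{-1}G[b^2g|f_1|/r]$. Since $\delta$ is arbitrary, \eqref{eq:small} gives $G[b^2g]\to0$.

\emph{Step 4. The function $h$ is almost constant.} We show that $G[r^p|h'|^2]\to0$. We may assume that $h$ is nonconstant, so that $\rho>0$ on $\overline D$. Then
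$$\Delta\sqrt\rho=-2\rho^{-1/2}|h'|^2-\tfrac14\rho^{-3/2}|\nabla\rho|^2.$$
The mixed term in $\Delta(r^p\sqrt\rho)$ is at most
$$Kr^{p-1}\rho^{-1/2}|\nabla u||\nabla\rho|\le\tfrac14r^p\rho^{-3/2}|\nabla\rho|^2+K^2\sqrt\rho\,g.$$
Hence $\Delta(r^p\sqrt\rho)\le-2r^p|h'|^2+K\sqrt\rho\,g$. As $r^p\sqrt\rho\ge0$, we obtain
$$2G[r^p|h'|^2]\le r(0)^p+KG[\rho g]^{1/2}G[g]^{1/2}\to0.$$

\emph{Step 5. The contradiction.} Let $Y=(v-au,\delta u,\delta v)$, so that $\delta r\le|Y|\le2r$. We have
$$|\nabla Y|^2\le2(b^2+\delta^2)|\nabla u|^2+2r^2|h'|^2,\qquad|\Delta Y|\le2|h'||\nabla u|.$$
Therefore, with $K_\delta$ depending only on $p$ and $\delta$,
$$\Delta|Y|^p\le K\delta^{\min\{p,2\}}g+K_\delta\bigl(b^2g+r^p|h'|^2\bigr)+K\bigl(r^p|h'|^2g\bigr)^{1/2}.$$
By \eqref{eq:small} and Steps 3 and 4, $\limsup\|v-au\|_p^p\le K\delta^{\min\{p,2\}}$ for every $\delta$. Since $|a|\le1$, this forces $\limsup\|v\|_p\le1$, a contradiction.
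\end{proof}

\begin{remark}
The argument does not determine the value of $C_p(2)$. Also, the domains used for $d\ge3$ vary along the extremal sequence, so we make no claim about the best constant on a prescribed domain such as the ball.
\end{remark}

\end{document}
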